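\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}

\title[The modified KPZ class]{Stationary fluctuations in the modified KPZ class at fixed asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts a ``modified KPZ'' class for a self-interacting mode that is also driven by the square of a diffusive mode. Its dynamical exponent should be $3/2$, but its scaling limit has not been identified. We determine this limit for a family of finite-range oscillator chains conserving volume and energy. No parameter of the dynamics is scaled. On the time scale $N^{3/2}$, the energy fluctuation field converges to the unique energy solution of a scale-invariant stochastic Burgers equation whose linear part is a totally skewed $\frac32$-stable generator. The limits form a continuous family of non-Gaussian processes, with a two-point function that is neither the KPZ one nor a L\'evy one. The main tool is a second-order Boltzmann--Gibbs principle with the KPZ-order error. It is obtained from the difference between the velocities of the two modes, where the spectral gap alone would give the diffusive error.
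\end{abstract}
\maketitle

\section{Introduction}

The equilibrium fluctuations of a one-dimensional system with several conservation laws split into normal modes, each travelling at its own velocity. Nonlinear fluctuating hydrodynamics (NFH) \cite{Spohn} predicts how a mode spreads from the second derivatives of the macroscopic currents. Let $\mathbf G^i_{jj}$ be the coefficient of the square of mode $j$ in the current of mode $i$. For two modes with distinct velocities, the predictions were classified in \cite{SS}; see also \cite{PSSS}. The possible behaviours are diffusive, KPZ, L\'evy, and one more, which occurs when
\begin{equation}\label{eq:cell}
\mathbf G^1_{11}\ne0,\qquad \mathbf G^1_{22}\neq0,\qquad \mathbf G^2_{11}=\mathbf G^2_{22}=0 .
\end{equation}
In this case mode $2$ is diffusive. The self-coupling of mode $1$ would by itself produce KPZ behaviour, and its coupling to mode $2$ would by itself produce $\frac32$-L\'evy behaviour. Both mechanisms have dynamical exponent $3/2$, so neither dominates. The outcome is called the \emph{modified KPZ class}. Its scaling function is known only through the mode-coupling approximation. As far as we know, no limit process has been identified and no microscopic system has been proved to belong to this class.

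Three lines of rigorous work come close. First, the $\frac32$-L\'evy behaviour is proved for harmonic chains with conservative noise \cite{BGJ,JKO}. There $\mathbf G^1_{11}=0$ and the limit is linear. Second, stochastic Burgers equations have been derived for the normal modes of weakly asymmetric systems with two conservation laws \cite{CGMO,DS}. In that regime the term $\mathbf G^1_{22}$ disappears in the limit. Third, fractional Burgers equations have been obtained from particle systems with long jumps \cite{GJ18,Seth}, where the fractional operator is built into the microscopic dynamics; see \cite{CCGO} for several species. For finite-range systems at fixed asymmetry, the available results include bounds on the diffusivity \cite{LQSY,QV}, and convergence to the KPZ fixed point for exclusion processes by comparison with TASEP \cite{QS}.

In this paper we identify the modified KPZ limit at fixed asymmetry. We take the harmonic Bernardin--Stoltz chain \cite{BS} and give each site an internal energy, which is transported by a nonlinear finite-range drift. A bond noise conserves only volume and energy, and \eqref{eq:cell} holds for generic parameters. We prove that the energy field, on space scale $N$ and time scale $N^{3/2}$, converges to the solution of
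\begin{equation}\label{eq:SBE}
\partial_tu=\tfrac16(w\partial_x)^{3/2}u-g\,\partial_x(u^2)+\sqrt{2\nu}\,|\partial_x|^{3/4}\dot{\mathcal W},\qquad \nu=\frac{|w|^{3/2}}{6\sqrt2}.
\end{equation}
Here $w$ is the difference of the two velocities, $g=\mathbf G^1_{11}$, and $\dot{\mathcal W}$ is a space-time white noise. Equation \eqref{eq:SBE} is invariant under the KPZ scaling, and the ratio $g/\nu$ cannot be scaled away. The modified KPZ class therefore contains a whole line of fixed points.

The strategy is the one used by Da Cunha and Sasada \cite{DS}, which builds on \cite{GJ14}. One follows a normal mode in its moving frame, replaces its current by a quadratic function of the conserved fields through a dyadic Boltzmann--Gibbs principle, and identifies the limit as an energy solution. In \cite{DS}, the separation of the velocities serves to remove the terms involving the other mode. We also use it inside the Boltzmann--Gibbs principle. The step from scale $L$ to scale $2L$ costs $L$ per site when it rests on the spectral gap, which is too much at fixed asymmetry. However, an energy fluctuation of wavelength $L$ is shared with the volume waves of wavelength $L^{1/2}$, and these waves carry it away at speed $w$. An explicit test function expressing this fact lowers the cost to $L^{1/2}$ (Lemma~\ref{lem:ren}). This is the main new estimate.

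The other ingredients are adapted from earlier work. The corrector of Section~\ref{sec:mart} is a version of the one in \cite{BGJ}. The use of the antisymmetric part of the generator to improve variance bounds is in the spirit of \cite{LQSY}, and the summations by parts of Section~\ref{sec:spec} follow \cite{GJS}. The uniqueness proof combines the method of \cite{GuJ,GP} with the graded sector argument of \cite{SVY,HTV}. Scaling-critical equations are treated along these lines in \cite{GPP}. We include the proof in the form we need and claim no novelty for the method.

In our chains the volume mode has an exactly linear drift. We make no claim about general systems satisfying \eqref{eq:cell}, where cubic terms in the current of mode $2$ may produce logarithmic corrections.

\subsection*{Outline of the paper}
Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:current} expands the energy current, and Section~\ref{sec:spec} collects the variance estimates. The Boltzmann--Gibbs principle is proved in Section~\ref{sec:BG}. The fractional operator and the noise are derived in Section~\ref{sec:mart}. Section~\ref{sec:uniq} proves uniqueness of energy solutions, and Section~\ref{sec:ident} identifies the limit and establishes its properties. The coupling matrices are computed in the appendix.

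\subsection*{General notation}
\begin{itemize}
\item For a random variable, $\|\cdot\|$ is the $L^2$ norm and $\|\cdot\|_{L^1}$ the $L^1$ norm.
\item We write $\hat\varphi(\xi)=\int\varphi(x)e^{-i\xi x}dx$. Complex powers use the principal branch.
\item $\cT$ is the space of real functions with $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$. It is dense in $L^2(\R)$.
\item If $F=F_0$ is a local function, $F_x$ is its translate by $x$.
\item $\nabla_1,\nabla_2$ are the forward differences of a kernel in its two variables.
\item Constants $C$ may depend on the model and on fixed test functions, but not on the scales $N,R,L,\delta$ or on time.
\end{itemize}

\section{The oscillator chain with internal energy}\label{sec:model}

\subsection{The model}
Each site $x$ of the ring $\Z/R\Z$ carries a volume $\eta_x\in\R$ and an internal energy $\zeta_x>0$. Its total energy is $e_x=\frac12\eta_x^2+\zeta_x$. Fix $c\in\R$ and a polynomial $J$ in finitely many of the variables $\zeta_y$, such that
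\begin{equation}\label{eq:hyp}
\zeta_x\text{ divides }J_{x-1}-J_x,\qquad \sum_x\partial_{\zeta_x}(J_{x-1}-J_x)=0 .
\end{equation}
The drift of the chain is the vector field
\[
A=\sum_x\frac c2(\eta_{x-1}-\eta_{x+1})\,\partial_{\eta_x}+\sum_x(J_{x-1}-J_x)\,\partial_{\zeta_x}.
\]
The basic example is the Volterra drift $J=\lambda\zeta_0\zeta_1$. More generally, $J$ may be the sum of all products of $n\ge2$ consecutive variables that contain $\zeta_0\zeta_1$, or any linear combination of such sums.

The noise is of Kipnis--Marchioro--Presutti type. For the bond $\{x,x+1\}$, put
\[
\sigma_x=\eta_x+\eta_{x+1},\qquad d_x=\eta_x-\eta_{x+1},\qquad U_x=\tfrac14d_x^2+\zeta_x+\zeta_{x+1},
\]
so that $e_x+e_{x+1}=\frac14\sigma_x^2+U_x$. At rate one, the bond keeps $\sigma_x$ and $U_x$ and is otherwise resampled. The new value of $(\frac14d_x^2,\zeta_x,\zeta_{x+1})/U_x$ has the Dirichlet law with parameters $(\frac12,1,1)$, and the new sign of $d_x$ is uniform. Let $\E_x$ denote the average over this resampling. The generator is $S+A$, where $S=\sum_x(\E_x-1)$.

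By \eqref{eq:hyp}, the flow of $A$ keeps the $\zeta_x$ positive. The dynamics conserves $\sum\eta_x$ and $\sum e_x$, so it is defined for all times.

\subsection{Invariant measures}
Let $\mu_{m,T}$ be the product measure under which $\eta_x$ is Gaussian with mean $m$ and variance $T$, and $\zeta_x$ is exponential with mean $T$. The operator $\E_x$ is a conditional expectation under $\mu_{m,T}$. The field $A$ is divergence free and preserves the density of $\mu_{m,T}$. Hence $\mu_{m,T}$ is invariant, and the time-reversed process has generator $S-A$. In other words, it is the same model with $(-c,-J)$ in place of $(c,J)$.

Shifting $\eta$ and rescaling $(\eta,\zeta)$ only changes $J$. We therefore start the process from $\mu=\mu_{0,1}$ from now on. We write $\bar e_x=e_x-\frac32$ and $\bar\zeta_x=\zeta_x-1$, and set $\chi=\|\bar e_x\|^2=\frac32$.

\subsection{Currents and the fluctuation field}
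With $\pi_x=\eta_x\eta_{x+1}$ and the discrete Laplacian $\Delta$, we have
\begin{equation}\label{eq:cons}
S\eta_x=\tfrac12\Delta\eta_x,\qquad Se_x=\tfrac12\Delta e_x,\qquad Ae_x=j_{x-1}-j_x,\qquad j_x=\tfrac c2\pi_x+J_x .
\end{equation}
Let $\Phi(T)$ be the mean of $J$ under $\mu_{0,T}$, and define
\[
v=\tfrac23\Phi'(1),\qquad w=c-v,\qquad g=\tfrac29\sqrt\chi\,\Phi''(1).
\]
The volume mode has velocity $c$ and the energy mode has velocity $v$. \emph{We assume throughout that $w\ne0$.} Condition \eqref{eq:cell} then holds exactly when $g\neq0$; see the appendix.

Let $N\ge1$ be a real scaling parameter and let $R=R_N$ satisfy $R/N\to\infty$. We use $\tau$ for microscopic time. For a Schwartz function $\varphi$, put
\[
\varphi_x(\tau)=\sum_{i\in\Z}\varphi\Big(\frac{x+iR-v\tau}{N}\Big),\qquad
u^N_t(\varphi)=\frac1{\sqrt{\chi N}}\sum_x\varphi_x(\tau)\,\bar e_x(\tau)\Big|_{\tau=tN^{3/2}} .
\]

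\subsection{Energy solutions}
Let $\cD$ be the Fourier multiplier with symbol $\frac16(iw\xi)^{3/2}$. Its adjoint $\cD^*$ has symbol $\frac16(-iw\xi)^{3/2}$. Both symbols have real part $-\nu|\xi|^{3/2}$, and both operators preserve $\cT$. Set
\[
q(\varphi)=2\nu\int|\xi|^{3/2}|\hat\varphi(\xi)|^2\,\frac{d\xi}{2\pi}.
\]
Fix a smooth probability density $\rho$ supported in $[1,2]$, and let $\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$. For a standard white noise $u$, let $B^\delta(u,f)$ be the double Wiener integral of the kernel $f(x)\rho_\delta(y-x)$. It is a regularization of $\int fu^2$.

\begin{definition}\label{def:es}
A process $(u_t(\varphi))_{t\ge0,\,\varphi\in\cT}$ is an \emph{energy solution} of \eqref{eq:SBE} if the following conditions hold.
\begin{enumerate}
\item[(i)] Each $u_t$ is a standard white noise, and $t\mapsto u_t(\varphi)$ is continuous in $L^2$.
\item[(ii)] For each $\varphi\in\cT$, there is a continuous martingale $M(\varphi)$ in the filtration of $u$, with bracket $q(\varphi)t$, such that for $0<\delta\le1$ and $0\le t-s\le1$,
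\begin{multline}\label{eq:energy}
\Big\|u_t(\varphi)-u_s(\varphi)-\int_s^t\big[u_r(\cD^*\varphi)+gB^\delta(u_r,\varphi')\big]dr-M_t(\varphi)+M_s(\varphi)\Big\|\\
\le C\delta^{1/4}(t-s)^{1/2}.
\end{multline}
\item[(iii)] For every $t_0>0$, the process $(u_{t_0-t})_{t\le t_0}$ satisfies (ii) with $(-w,-g)$ in place of $(w,g)$.
\end{enumerate}
\end{definition}

By (i), $F(u_t)$ is defined and $L^2$-continuous in $t$ for every square-integrable function $F$ of white noise. In particular, $u_t(\varphi)$ is defined for all $\varphi\in L^2(\R)$.

\subsection{Main results}

\begin{theorem}[Stationary fluctuations]\label{thm:main}
Assume \eqref{eq:hyp} and $w\ne0$. Equation \eqref{eq:SBE} has an energy solution $u$, which is unique in law. For all times $t_1,\dots,t_n\ge0$ and Schwartz functions $\varphi_1,\dots,\varphi_n$, the vector $(u^N_{t_i}(\varphi_i))_{i\le n}$ converges to $(u_{t_i}(\varphi_i))_{i\le n}$ as $N\to\infty$, in law and with all moments.
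\end{theorem}

\begin{theorem}[Properties of the limit]\label{thm:prop}
Let $u$ be the energy solution of \eqref{eq:SBE}.
\begin{enumerate}
\item[(a)] For every $a>0$, the process $a^{-1/2}u_{a^{3/2}t}(\varphi(\cdot/a))$ has the same law as $u_t(\varphi)$.
\item[(b)] For $\varphi,\psi\in\cT$, as $t\to0$,
\begin{align}
\E[u_t(\varphi)u_0(\psi)]&=\langle\varphi,\psi\rangle+t\langle\cD^*\varphi,\psi\rangle+o(t),\label{eq:two}\\
\E[u_t(\varphi)u_0(\psi)^2]&=2gt\int\varphi'\psi^2\,dx+o(t).\label{eq:three}
\end{align}
\item[(c)] The two-point function of $u$ is not of the form $t^{-2/3}f(x/t^{2/3})$ with $f$ a probability density of finite variance. In particular, it is not given by the KPZ scaling function of \cite{PS}.
\item[(d)] If $g\ne0$, then $u$ is not Gaussian, and its two-point function is not the transition kernel of a L\'evy process.
\end{enumerate}
\end{theorem}

\begin{remark}
By (b), the law of $u$ determines $\nu$ and $g$. Their ratio is unchanged by a linear change of time, so different values of $g/\nu$ give different fixed points. For $J=\lambda\zeta_0\zeta_1$, this ratio is a constant multiple of $\lambda/|c-\frac43\lambda|^{3/2}$ and takes every real value. The limit depends on the drift $J$ only through $\Phi'(1)$ and $\Phi''(1)$.
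\end{remark}

\section{Expansion of the energy current}\label{sec:current}

For this model, the equivalence of ensembles can be replaced by exact identities.

\begin{definition}
A local polynomial $F$ is \emph{fast} if $\E_xF=0$ for some bond $\{x,x+1\}$. We write $F\equiv F'$ if $F-F'$ is a finite sum of fast functions. An \emph{$n$-product} is a product of $n$ centred one-site polynomials at distinct sites. A function has \emph{order $n$} if it is a finite linear combination of fast functions and of $m$-products with $m\ge n$.
\end{definition}

We will use three simple facts. The difference between $F$ and the function obtained by exchanging two neighbouring sites is fast. A function that is fast at a bond remains so after multiplication by a function of the other sites. Two products carried by different sets of sites are orthogonal.

Let $\vartheta_x=\frac14(d_x^2+\E_xd_x^2)$ and $\hat\jmath_x=j_x-\Phi(1)-v\bar e_x$.

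\begin{lemma}\label{lem:alg}
We have
\begin{equation}\label{eq:zeta}
\vartheta_0-1\equiv\bar\zeta_0\equiv\tfrac23\bar e_0-\tfrac13\pi_0 .
\end{equation}
The functions $\bar\zeta_0-\frac23\bar e_0$, $\ \eta_0^2-1-\frac23\bar e_0$ and $\hat\jmath_0$ have order two. The function
\[
\hat\jmath_0-\tfrac w2\pi_0-\tfrac12\Phi''(1)\bar\zeta_0\bar\zeta_1
\]
has order three.
\end{lemma}

\begin{proof}
The Dirichlet law gives $\E_0d_0^2=\frac45U_0$ and $\E_0\zeta_0=\frac25U_0$. Hence
\[
\E_0\vartheta_0=\tfrac25U_0,\qquad \E_0e_0=\tfrac18\sigma_0^2+\tfrac12U_0,\qquad \E_0\pi_0=\tfrac14\sigma_0^2-\tfrac15U_0 .
\]
This proves \eqref{eq:zeta}. Since $\eta_0^2-1=2(\bar e_0-\bar\zeta_0)$, the first two functions have order two.

The quantity $\E_x[\zeta_x^a\zeta_{x+1}^b]/(a!\,b!)$ depends on $(a,b)$ only through $a+b$. Moving exponents across bonds one unit at a time, we get
\[
\prod_y\frac{\zeta_y^{n_y}}{n_y!}\equiv\zeta_0\cdots\zeta_{n-1},\qquad n=\sum_yn_y .
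\]
Both sides have mean $T^n$ under $\mu_{0,T}$. So if $\Phi(T)=\sum c_nT^n$, then $J\equiv\sum_nc_n\prod_{y=0}^{n-1}(1+\bar\zeta_y)$. Expand the products and use $\bar\zeta_y\equiv\bar\zeta_0$ and $\bar\zeta_y\bar\zeta_z\equiv\bar\zeta_0\bar\zeta_1$ for $y\ne z$. Up to a function of order three, this gives
\[
J=\Phi(1)+\Phi'(1)\bar\zeta_0+\tfrac12\Phi''(1)\bar\zeta_0\bar\zeta_1 .
\]
The remaining claims follow from \eqref{eq:zeta}, because $\frac c2-\frac13\Phi'(1)=\frac w2$.
\end{proof}

\section{Spectral estimates}\label{sec:spec}

For polynomials $F$ and $G$, define
\[
\|G\|_1^2=\langle G,-SG\rangle_\mu=\sum_x\|G-\E_xG\|^2,\qquad \|F\|_{-1}=\sup_{\|G\|_1\le1}\langle F,G\rangle_\mu .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:flow}
\Big\|\sum_xF^{(x)}\Big\|_{-1}^2\le\sum_x\|F^{(x)}\|^2\qquad\text{if }\E_xF^{(x)}=0\text{ for all }x .
\end{equation}

Fix macroscopic times $s\le t$ with $h=t-s\le1$. For a polynomial $F$ whose coefficients depend smoothly on $\tau$, put
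\[
I(F)=\Big\|N^{-3/2}\int_{sN^{3/2}}^{tN^{3/2}}F\big(\tau,\eta(\tau),\zeta(\tau)\big)\,d\tau\Big\|.
\]
In all bounds on $I$, the norms on the right are understood as suprema over $\tau$.

\begin{lemma}\label{lem:KV}
We have
\begin{align}
I(F)&\le h\|F\|,\label{eq:static}\\
I(F)&\le Ch^{1/2}N^{-3/4}\|F\|_{-1},\label{eq:KV}\\
I\big((\partial_\tau+A)G\big)&\le2N^{-3/2}\|G\|+Ch^{1/2}N^{-3/4}\|G\|_1 .\label{eq:hypo}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from stationarity. The second is the Kipnis--Varadhan inequality, which we recall. Give $\eta_x$ degree one and $\zeta_x$ degree two. Then $S$ is a symmetric operator on the finite-dimensional space of polynomials of any given maximal degree. If $\|F\|_{-1}<\infty$, we can thus write $F=-SG$ with $G$ a polynomial and $\|G\|_1=\|F\|_{-1}$. Adding Dynkin's formulas for $G$ along the process and along its time reversal shows that $2\int F\,d\tau$ is a sum of two martingale increments. Each has variance $2\int\|G\|_1^2\,d\tau$.

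For \eqref{eq:hypo}, write $(\partial_\tau+A)G=(\partial_\tau+S+A)G-SG$. Apply Dynkin's formula to the first term and \eqref{eq:KV} to the second.
\end{proof}

For a one-site function $\alpha$ and an integer $L\ge1$, we will use the identity
\begin{equation}\label{eq:move}
\alpha_y-\frac1L\sum_{i=0}^{L-1}\alpha_{y+i}=\sum_{i=0}^{L-2}\Big(1-\frac{i+1}L\Big)(\alpha_{y+i}-\alpha_{y+i+1}),
\end{equation}
and its mirror image. Each difference on the right is fast.

\begin{lemma}[Terms of order three]\label{lem:three}
Let $|a_x(\tau)|\le1$, and suppose that for each $\tau$ these weights vanish outside an interval of length $3N$. Let $F$ be fast, or an $n$-product with $n\ge3$ carried by an interval of length $5N$. Then
\[
I\Big(\sum_xa_xF_x\Big)\le CN^{-1/20}.
\]
The constant depends only on $\|F\|$ in the first case, and on the one-site factors in the second. It does not depend on their positions.
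\end{lemma}

\begin{proof}
If $F$ is fast, \eqref{eq:flow} and \eqref{eq:KV} give the bound $CN^{-1/4}$.

Otherwise, let $L_1=\lceil N^{2/5}\rceil$ and $L_2=\lceil N^{4/5}\rceil$. First replace the rightmost factor by its average over $L_1$ sites to its right. By \eqref{eq:move}, the error is $\sum_y(\alpha_y-\alpha_{y+1})P_y$. Here $P_y$ does not involve the sites $y,y+1$, and is a sum of at most $L_1$ orthogonal products with bounded coefficients. Only $O(N)$ bonds occur. By \eqref{eq:flow}, the squared $\|\cdot\|_{-1}$ norm of the error is at most $CNL_1$.

Next replace the leftmost factor by its average over $L_2$ sites to its left. The corresponding $P_y$ is now a sum of at most $L_1L_2$ products with coefficients $O(1/L_1)$. These are orthogonal, because an unmoved factor in the middle determines $x$. The squared $\|\cdot\|_{-1}$ norm of this error is at most $CNL_2/L_1$.

What remains is a sum of $O(NL_1L_2)$ orthogonal products with coefficients $O(1/(L_1L_2))$. Its squared $L^2$ norm is at most $CN/(L_1L_2)$. By \eqref{eq:KV} and \eqref{eq:static}, the three contributions to $I$ are at most $CN^{-1/20}$, $CN^{-1/20}$ and $CN^{-1/10}$.
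\end{proof}

\begin{lemma}\label{lem:two}
If $\sum_xb_x(\tau)^2\le1$, then $I(\sum_xb_x\pi_x)\le CN^{-3/8}$.
\end{lemma}

\begin{proof}
Average the factor $\eta_{x+1}$ over $L=\lceil N^{3/4}\rceil$ sites to its right. As above, the error has squared $\|\cdot\|_{-1}$ norm at most $CL$, and the remainder has squared $L^2$ norm at most $C/L$.
\end{proof}

\section{The second-order Boltzmann--Gibbs principle}\label{sec:BG}

For real $L\ge1$, let $\rho^L(r)=\int_{(r-1)/L}^{r/L}\rho(y)\,dy$, a probability on $\Z$. For a Schwartz function $f$, set
\[
\mathcal E_L(f)=\sum_xf_x(\tau)\,\bar e_x\sum_r\rho^L(r)\,\bar e_{x+r}.
\]

\begin{theorem}[Second-order Boltzmann--Gibbs principle]\label{thm:BG}
For every Schwartz function $f$, every $\delta\in(0,1]$ and all large $N$,
\[
I\Big(\sum_xf_x\big(\hat\jmath_x-\tfrac w2\pi_x\big)-\tfrac29\Phi''(1)\,\mathcal E_{\delta N}(f)\Big)\le C\big(h^{1/2}\delta^{1/4}+N^{-1/20}\log N\big).
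\]
\end{theorem}

By linearity and a partition of unity, we may assume that $f$ is smooth, supported in an interval of length $2$, and that $\|f\|_{C^2}\le1$. The weights $a_x=f_x(\tau)$ then satisfy
\begin{equation}\label{eq:a}
|a_x|\le1,\qquad|a_{x+1}-a_x|\le C/N,\qquad|\partial_\tau a_x+v(a_{x+1}-a_x)|\le C/N^2 .
\end{equation}
Let $L_0$ be a constant much larger than the ranges of the local functions in Lemma~\ref{lem:alg}.

\begin{lemma}[Renormalization step]\label{lem:ren}
For $L_0\le L\le N/2$,
\[
I(\mathcal E_L-\mathcal E_{2L})\le C\big(h^{1/2}(L/N)^{1/4}+N^{-1/20}\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the test function.} Let $\ell=\lceil L^{1/2}\rceil$ and $p(y)=(1-y)(1-3y)$. Define
\[
\gamma_0=\tfrac12,\qquad \gamma_r=p\big((r-1)/\ell\big)\ \text{ for }1\le r\le\ell,\qquad \gamma_r=0\ \text{ for }r>\ell .
\]
Since $p(0)=1$, $p(1)=0$ and $\int_0^1p=0$, we have
\begin{equation}\label{eq:gamma}
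\gamma_1=1,\qquad|\gamma_{r+1}-\gamma_r|\le C/\ell\ \ (r\ge1),\qquad\Big|\sum_r\gamma_r\Big|\le C .
\end{equation}
The function
\[
Z_y=\sum_{r\ge0}\gamma_r\,\eta_y\eta_{y+r}-\tfrac12
\]
measures the energy of the volume waves of wavelength $\ell$. It obeys an exact conservation law under the drift:
\[
AZ_y=\mathcal J_{y-1}-\mathcal J_y,\qquad \mathcal J_y=\frac c2\sum_{r\ge0}\gamma_r\big(\eta_y\eta_{y+r+1}+\eta_{y+1}\eta_{y+r}\big)-\frac c2 .
\]
Call $O_y=\sum_{r=1}^{\ell+1}o_r\eta_y\eta_{y+r}$ a \emph{balanced form} if $|o_r|\le C$ and $|\sum_ro_r|\le C$. By \eqref{eq:gamma}, there are balanced forms $O,O',O''$ such that
\begin{equation}\label{eq:diag}
Z_y=\tfrac12(\eta_y^2-1)+O_y,\qquad \mathcal J_y-vZ_{y+1}=\tfrac w2(\eta_{y+1}^2-1)+O'_y+O''_{y+1}.
\end{equation}

Let $W(r)=\int_{r/2L}^{r/L}\rho$. This function is bounded by $1$ and supported in $[L,4L]$. Moreover $W(r)-W(r-1)=\rho^L(r)-\rho^{2L}(r)=O(1/L)$. Our test function is
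\[
G=\sum_{x,y}K(x,y)\,\bar e_xZ_y,\qquad K(x,y)=a_xW(y-x).
\]
Note that $|\nabla_1K|+|\nabla_2K|\le C/L$.

\emph{Step 2: the norms of $G$.} The terms $\bar e_xZ_y$ that occur are orthogonal, and $\|Z_y\|^2\le C\ell$. Hence
\begin{equation}\label{eq:G0}
\|G\|^2\le CNL\ell\le CN^{5/2}.
\end{equation}
We claim that
\begin{equation}\label{eq:G1}
\|G\|_1^2\le CNL^{1/2}.
\end{equation}
Only $O(N)$ bonds contribute. Fix one of them, $\{z,z+1\}$. It suffices to find a function unchanged by resampling this bond, at squared distance at most $CL^{1/2}$ from $G$. Two disjoint groups of terms of $G$ involve the bond.

The first group has $x\in\{z,z+1\}$. Since $\bar e_z+\bar e_{z+1}$ is unchanged, this group reduces to $\bar e_{z+1}\sum_y\nabla_1K(z,y)Z_y$. Its squared norm is at most $C\ell/L$.

The second group is $\sum_yY_yZ_y^{z}$. Here $Y_y=\sum_xK(x,y)\bar e_x$, and $Z^z_y$ is the sum of the monomials of $Z_y$ containing $\eta_z$ or $\eta_{z+1}$, with squares centred. There are $O(\ell)$ such monomials in all, and they have $z-\ell\le y\le z+1$. They are orthogonal, and independent of the relevant $Y_y$, which depend only on sites to the left of $z-\ell$. For these $y$,
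\[
\|Y_z\|^2\le CL,\qquad\|Y_y-Y_z\|^2\le CL(\ell/L)^2\le C .
\]
So replacing $Y_y$ by $Y_z$ costs at most $C\ell$ in squared norm. Finally, since $\gamma_1=1$,
\[
\sum_yZ^z_y=\tfrac12\sigma_z^2-1+\sum_{y\ne z,z+1}\big(\gamma_{|y-z|}\,\eta_z+\gamma_{|y-z-1|}\,\eta_{z+1}\big)\eta_y .
\]
Up to unchanged terms, this equals $\eta_{z+1}\sum_{y\ne z,z+1}(\gamma_{|y-z-1|}-\gamma_{|y-z|})\eta_y$, whose squared norm is at most $C/\ell$. Multiplying by $Y_z$ gives $CL/\ell$. This proves \eqref{eq:G1}.

By \eqref{eq:hypo}, \eqref{eq:G0} and \eqref{eq:G1},
\begin{equation}\label{eq:IG}
I\big((\partial_\tau+A)G\big)\le C\big(h^{1/2}(L/N)^{1/4}+N^{-1/4}\big).
\end{equation}

\emph{Step 3: the action of the drift.} By \eqref{eq:cons} and summation by parts, $(\partial_\tau+A)G=T_1+T_2+T_3$, where
\begin{align*}
T_1&=\sum_{x,y}\nabla_2K(x,y)\,\bar e_x\,(\mathcal J_y-vZ_{y+1}),\qquad T_2=\sum_{x,y}\nabla_1K(x,y)\,\hat\jmath_x\,Z_y,\\
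T_3&=\sum_{x,y}\big[\partial_\tau a_x\,W(y-x)+v(a_{x+1}-a_x)W(y-x-1)\big]\,\bar e_xZ_y .
\end{align*}
By \eqref{eq:a}, the bracket in $T_3$ is $O(1/(NL))$. Hence $\|T_3\|^2\le C\ell/(NL)$, and $I(T_3)\le CN^{-1/2}$.

Now insert \eqref{eq:diag} in $T_1$ and $T_2$. By Lemma~\ref{lem:alg}, $\frac w2(\eta_{y+1}^2-1)$ equals $\frac w3\bar e_{y+1}$ plus a function of order two. The contribution of $\frac w3\bar e_{y+1}$ to $T_1$ is exactly
\[
\tfrac w3\,(\mathcal E_L-\mathcal E_{2L}).
\]
Every other term of $T_1+T_2$ has the form $\sum_{x,y}K'(x,y)F_xF'_y$. Here $F$ is $\bar e$ or $\hat\jmath$, and the kernel $K'$ is $O(1/L)$ and supported where $|y-x|\le 4L+2$, $y-x\ge L-2$ and $x$ lies in an interval of length $3N$. There are two cases.

In the first case, $F'$ is a fixed local function and $F_xF'_y$ has order three. We apply Lemma~\ref{lem:three} for each of the $O(L)$ values of $y-x$. The total contribution to $I$ is at most $CN^{-1/20}$.

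In the second case, $F'$ is a balanced form. Write
\[
F'_y=\Big(\sum_ro_r\Big)\pi_y+\sum_{r=1}^{\ell}P_r\,\eta_y(\eta_{y+r+1}-\eta_{y+r}),\qquad P_r=\sum_{r'>r}o_{r'}=O(\ell).
\]
The term with $\pi_y$ belongs to the first case. The rest contributes
\[
\sum_z(\eta_{z+1}-\eta_z)\sum_{r=1}^\ell P_r\,\eta_{z-r}\sum_xK'(x,z-r)F_x .
\]
The innermost sum has squared norm at most $C/L$, and depends only on sites to the left of $z-\ell$. The terms with different $r$ are therefore orthogonal. By \eqref{eq:flow}, the squared $\|\cdot\|_{-1}$ norm of the whole expression is at most $CN\ell^3/L\le CNL^{1/2}$. Its contribution to $I$ is at most $Ch^{1/2}(L/N)^{1/4}$.

Comparing with \eqref{eq:IG} and dividing by $w\neq0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BG}]
Choose $n$ such that $L=2^{-n}\delta N\in[L_0,2L_0)$. By Lemma~\ref{lem:alg}, $\hat\jmath_0-\frac w2\pi_0$ equals $\frac12\Phi''(1)\bar\zeta_0\bar\zeta_1$ up to order three. We also have $\bar\zeta_0\bar\zeta_1\equiv\sum_r\rho^L(r)\bar\zeta_0\bar\zeta_r$. For $r\ge L_0$, the difference
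\[
\bar\zeta_0\bar\zeta_r-\tfrac49\bar e_0\bar e_r=(\bar\zeta_0-\tfrac23\bar e_0)\bar\zeta_r+\tfrac23\bar e_0(\bar\zeta_r-\tfrac23\bar e_r)
\]
has order three. So Lemma~\ref{lem:three} proves the theorem with $\mathcal E_L$ in place of $\mathcal E_{\delta N}$. It remains to sum Lemma~\ref{lem:ren} over the $n\le C\log N$ dyadic scales between $L$ and $\delta N$.
\end{proof}

\section{Martingale decomposition}\label{sec:mart}

Fix $\varphi\in\cT$. It remains to treat the term $\frac w2\pi_x$ of the current. We will see that it produces both the operator $\cD$ and the noise.

For a symmetric kernel $H$, let $Q=\sum_{x,y}H(x,y)\eta_x\eta_y$, and put
\[
\Xi_x=\sum_y\nabla_1H(x,y)\eta_y,\qquad\kappa_x=\nabla_1\nabla_2H(x,x).
\]
When the bond $\{x,x+1\}$ is resampled and $d_x$ becomes $d_x'$, the function $Q$ jumps by
\begin{equation}\label{eq:jump}
-(d_x'-d_x)\,\Xi_x+\tfrac14(d'_x-d_x)^2\kappa_x .
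\end{equation}
The average of $d'_x$ is zero, and that of $(d_x'-d_x)^2$ is $4\vartheta_x$. Hence
\begin{equation}\label{eq:LQ}
(S+A)Q=\sum_{x,y}(\mathsf TH)(x,y)\,\eta_x\eta_y+\sum_x\kappa_x\vartheta_x .
\end{equation}
Here $\mathsf T$ is the sum, over the two variables, of the difference operator with symbol $\cos\theta-1+ic\sin\theta$.

By Poisson summation, $(\varphi')_x(\tau)=\frac NR\sum_k\widehat{\varphi'}(Nk)e^{ik(x-v\tau)}$, where $k\in\frac{2\pi}R\Z$. Only values with $C^{-1}\le N|k|\le C$ occur. Let $\theta$ range over $\frac{2\pi}R\Z$ modulo $2\pi$, and write $p=\theta-k/2\in[-\pi,\pi)$. We choose
\begin{align*}
H(x,y)&=\frac N{R^2}\sum_{k,\theta}\widehat{\varphi'}(Nk)\,e^{-ikv\tau}\,e^{i\theta x+i(k-\theta)y}\,\frac{e^{-ik/2}\cos p}{\Lambda(k,p)},\\
\Lambda(k,p)&=2-2\cos(k/2)\cos p-2ic\sin(k/2)\cos p+ikv .
\end{align*}
This kernel is real and symmetric. On each Fourier mode, $\partial_\tau+\mathsf T$ acts as $-\Lambda$. So \eqref{eq:LQ} becomes
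\begin{equation}\label{eq:corr}
(\partial_\tau+S+A)Q=-\sum_x(\varphi')_x\,\pi_x+\sum_x\kappa_x(\vartheta_x-1).
\end{equation}
We used $\sum_x\kappa_x=0$, which holds because the mode $k=0$ is absent. For the same reason, $Q$ is centred.

\begin{lemma}\label{lem:H}
Let $\tilde\varphi=\frac1{2w}(-w\partial)^{3/2}\varphi=\frac3w\cD^*\varphi$. Uniformly in $\tau$, the following hold as $N\to\infty$:
\begin{enumerate}
\item[(a)] $\sum_x(\kappa_x-N^{-1/2}\tilde\varphi_x)^2\to0$, and in particular $\sum_x\kappa_x^2\le C$;
\item[(b)] $\sum H^2\le CN^{5/2}$ and $\sum(\nabla_1\nabla_1H)^2\le CN$;
\item[(c)] $N^{-3/2}\sum(\nabla_1H)^2\to\chi\,q(\varphi)/w^2$;
\item[(d)] the matrix $\nabla_1H$ has operator norm at most $CN^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\operatorname{Re}\Lambda\ge p^2/C$ and $\operatorname{Im}\Lambda=-k(w+O(p^2+k^2))$. Thus $|\Lambda|\ge(p^2+|k|)/C$ for large $N$. If $k=\xi/N$ and $p=P/\sqrt N$, then $N\Lambda\to P^2-iw\xi$. The sums over $\xi$ and $P$ have meshes $2\pi N/R$ and $2\pi\sqrt N/R$, which tend to zero. They converge to integrals by dominated convergence, uniformly for $\xi$ in the support of $\hat\varphi$.

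For (a), $\kappa$ is obtained from $(\varphi')_x$ by the Fourier multiplier
\[
\mathsf k(k)=\frac1R\sum_p\cos p\;\frac{2\cos(k/2)-2\cos p}{\Lambda}.
\]
The numerator equals $\Lambda+ik(c\cos p-v)+O(k^2)$, and $\sum_p\cos p=0$. Therefore
\[
\sqrt N\,\mathsf k(\xi/N)\longrightarrow\int\frac{iw\xi}{P^2-iw\xi}\,\frac{dP}{2\pi}=-\tfrac12(-iw\xi)^{1/2}.
\]
Since $-\frac12(-iw\xi)^{1/2}\,i\xi=\frac1{2w}(-iw\xi)^{3/2}$, Parseval's identity gives (a).

Part (b) follows from Parseval's identity and the lower bound on $|\Lambda|$. In the same way, the limit in (c) is
\[
\iint\frac{\xi^2|\hat\varphi(\xi)|^2P^2}{P^4+w^2\xi^2}\,\frac{dP}{2\pi}\frac{d\xi}{2\pi}=\frac{1}{2\sqrt{2|w|}}\int|\xi|^{3/2}|\hat\varphi(\xi)|^2\frac{d\xi}{2\pi}=\frac{\chi\,q(\varphi)}{w^2}.
\]
For (d), each fixed $k$ contributes a modulation composed with a Fourier multiplier. The multiplier is bounded by $C\sup_p(|p|+|k|)/(p^2+|k|)\le CN^{1/2}$. The weights $\frac NR|\widehat{\varphi'}(Nk)|$ have a bounded sum.
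\end{proof}

Let $M^Q$ be the Dynkin martingale of $Q$, and define
\[
M^N_t(\varphi)=\frac w{2\sqrt\chi}\,N^{-3/2}M^Q_{tN^{3/2}} .
\]

\begin{proposition}[Quadratic variation]\label{prop:QV}
The martingale $M^N(\varphi)$ satisfies $\|M^N_t-M^N_s\|^2\le C(t-s)$. It converges in law to a Brownian motion with variance $q(\varphi)t$.
\end{proposition}

\begin{proof}
The variables $\Xi_x$ are jointly Gaussian, and $\sum_x\|\Xi_x\|^2=\sum(\nabla_1H)^2=O(N^{3/2})$. By \eqref{eq:jump} and Lemma~\ref{lem:H}(a), the predictable bracket of $M^Q$ grows at the rate $4\sum_x\vartheta_x\Xi_x^2$, up to an error $O(N^{3/4})$ in $L^1$.

By Lemma~\ref{lem:H}(d), the covariance matrix of $\Xi$ has operator norm at most $CN$. So $\sum_x\Xi_x^2$ has variance at most $CN^{5/2}$. Next, for an integer $m\ge1$,
\[
\sum_x(\vartheta_x-1)\Xi_x^2=\sum_x\Xi_x^2\,\frac1m\sum_{i=0}^{m-1}(\vartheta_{x+i}-1)+\frac1m\sum_{i=0}^{m-1}\sum_x(\vartheta_x-1)(\Xi_x^2-\Xi_{x-i}^2).
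\]
We use H\"older's inequality, the equivalence of Gaussian moments, and $\sum_x\|\Xi_{x+1}-\Xi_x\|^2\le CN$ from Lemma~\ref{lem:H}(b). They bound the $L^1$ norm of this expression by $C(m^{-1/2}N^{3/2}+mN^{5/4})$. With $m=\lceil N^{1/6}\rceil$, this is $o(N^{3/2})$. Lemma~\ref{lem:H}(c) now gives the variance bound and $\langle M^N\rangle_t\to q(\varphi)t$ in $L^1$.

The expected sum of the fourth powers of the jumps of $M^N$ up to time $t$ is at most
\[
CtN^{-9/2}\sum_x(\|\Xi_x\|^4+\kappa_x^4)\le CtN^{-3/2}.
\]
A square-integrable martingale with these two properties and a continuous bracket converges to a Brownian motion \cite[Theorem 7.1.4]{EK}.
\end{proof}

Let $B^{N,\delta}_t(f)$ be the value of $\chi^{-1}\mathcal E_{\delta N}(f)$ at time $\tau=tN^{3/2}$.

\begin{corollary}[Martingale decomposition]\label{cor:dec}
For fixed $\delta\in(0,1]$, uniformly in $0\le t-s\le1$,
\begin{multline*}
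\Big\|u^N_t(\varphi)-u^N_s(\varphi)-\int_s^t\big[u^N_r(\cD^*\varphi)+gB^{N,\delta}_r(\varphi')\big]dr-M^N_t(\varphi)+M^N_s(\varphi)\Big\|\\
\le C\delta^{1/4}(t-s)^{1/2}+o(1).
\end{multline*}
\end{corollary}

\begin{proof}
By \eqref{eq:cons} and Taylor's formula,
\[
(\partial_\tau+S+A)\sum_x\varphi_x\bar e_x=\frac1N\sum_x(\varphi')_x\,\hat\jmath_x+O(N^{-3/2})\quad\text{in }L^2 .
\]
The term $v\bar e_x$ of the current has been cancelled by the moving frame. The Dynkin martingale of $u^N(\varphi)$ has variance $O(N^{-1/2})$. Hence, up to $o(1)$ in $L^2$,
\[
\sqrt\chi\,\big(u^N_t(\varphi)-u^N_s(\varphi)\big)=N^{-3/2}\int_{sN^{3/2}}^{tN^{3/2}}\sum_x(\varphi')_x\,\hat\jmath_x\,d\tau .
\]
By Theorem~\ref{thm:BG}, the part $\hat\jmath_x-\frac w2\pi_x$ gives $\sqrt\chi\,g\int_s^tB^{N,\delta}_r(\varphi')\,dr$, with the stated error.

For the part $\frac w2\pi_x$, we use \eqref{eq:corr} and Dynkin's formula. The boundary terms are of size $N^{-3/2}\|Q\|=O(N^{-1/4})$, and the martingale is $\sqrt\chi\,M^N$. In the term $\frac w2\sum_x\kappa_x(\vartheta_x-1)$, we replace $\vartheta_x-1$ by $\frac23\bar e_x$. The error is $o(1)$ by \eqref{eq:zeta}, \eqref{eq:flow}, \eqref{eq:KV} and Lemma~\ref{lem:two}. By Lemma~\ref{lem:H}(a) and \eqref{eq:static}, we may then replace $\kappa_x$ by $N^{-1/2}\tilde\varphi_x$. Since $\frac w3\tilde\varphi=\cD^*\varphi$, the result is $\sqrt\chi\int_s^tu^N_r(\cD^*\varphi)\,dr$.
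\end{proof}

\section{Uniqueness of energy solutions}\label{sec:uniq}

In this section all norms of functions refer to the white noise measure. Let $\mathcal P$ be the algebra of polynomials in the variables $u(\varphi)$, $\varphi\in\cT$. For $f=P(u(\varphi_1),\dots,u(\varphi_n))$, let $D_xf=\sum_i\partial_iP\,\varphi_i(x)$ be its Malliavin derivative.

Let $\mathcal L_0$ be the generator of the linear equation, that is, of \eqref{eq:SBE} with $g=0$. On the $n$-th Wiener chaos, it multiplies the Fourier kernel by $\sum_i\frac16(-iw\xi_i)^{3/2}$. Write $\mathcal L_0=-\cS+\mathcal A_0$, where $\cS$ is multiplication by $\nu\sum_i|\xi_i|^{3/2}$ and $\mathcal A_0$ is antisymmetric. Let $\cH_{\pm1}$ be the spaces with norms $|f|_{\pm1}=\|(1+\cS)^{\pm1/2}f\|$.

The operator $\cS$ is bounded on kernels with a fixed compact Fourier support and a fixed degree. Approximating such kernels by tensor products shows that $\mathcal P$ is a core for $\cS$. In the same way, the elements of $\mathcal P$ are dense in $\cH_1$ within each chaos.

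\subsection{The generator}
For $f\in\mathcal P$, let $\mathcal G^\delta f=g\sum_i\partial_iP\,B^\delta(u,\varphi_i')$.

\begin{lemma}\label{lem:gen}
As $\delta\to0$, $\mathcal G^\delta f$ converges in $\cH_{-1}$ to a limit $\mathcal Gf$. For $f,f'\in\mathcal P$,
\begin{equation}\label{eq:form}
\langle\mathcal Gf,f'\rangle=g\int\E\big[D_x^2f'\;\partial_xD_xf-\partial_xD_xf'\;D_x^2f\big]dx .
\end{equation}
The form $\mathfrak b(f,f')=\langle(\mathcal A_0+\mathcal G)f,f'\rangle$ is antisymmetric. If $f$ and $f'$ belong to the chaoses $n$ and $m$, then $\mathfrak b(f,f')=0$ for $|n-m|>1$, and otherwise
\begin{equation}\label{eq:sector}
|\mathfrak b(f,f')|\le C\sqrt{n+1}\;|f|_1|f'|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Expand $\partial_iP\,B^\delta(u,\varphi_i')$ in chaoses by the product formula. The terms containing a contraction converge in $L^2$. The other terms have a fixed kernel multiplied by $\widehat{\varphi_i'}(\xi_1+\xi_2)\hat\rho(\delta\xi_2)$. They converge in $\cH_{-1}$ by dominated convergence, since $\int(1+|\xi|^{3/2})^{-1}d\xi<\infty$.

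Gaussian integration by parts gives $\langle\mathcal Gf,f'\rangle=g\int\E[D_x^2(f'\,\partial_xD_xf)]\,dx$. We have
\[
D_x(\partial_xD_xf)=\tfrac12\partial_xD_x^2f,\qquad D_x^2(\partial_xD_xf)=\tfrac13\partial_xD_x^3f .
\]
Leibniz's rule and an integration by parts in $x$ then give \eqref{eq:form}. This expression is antisymmetric and vanishes unless $|n-m|=1$.

The bound for $\mathcal A_0$ holds because its symbol is at most that of $\cS$ in modulus. For $\mathcal G$, take $m=n+1$ and let $\hat f,\hat f'$ be the symmetric Fourier kernels. With all frequency integrals taken against $d\xi/2\pi$, the form is bounded by
\[
C\,n\,(n+1)!\int|\xi_1+\xi_2|\,|\hat f(\xi_1+\xi_2,\boldsymbol\xi)|\,|\hat f'(\xi_1,\xi_2,\boldsymbol\xi)| .
\]
Apply the Cauchy--Schwarz inequality with the weight $|\xi_1|^{3/2}+|\xi_2|^{3/2}$, and use
\[
\xi^2\int\frac{d\xi_1}{|\xi_1|^{3/2}+|\xi-\xi_1|^{3/2}}=C|\xi|^{3/2}.
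\]
By the symmetry of the kernels, the result is at most
\[
C\,n\,(n+1)!\;\frac{|f|_1}{\sqrt{n\cdot n!}}\;\frac{|f'|_1}{\sqrt{(n+1)(n+1)!}}=C\sqrt n\,|f|_1|f'|_1 .\qedhere
\]
\end{proof}

Let $\mathcal L=\mathcal L_0+\mathcal G$, which maps $\mathcal P$ to $\cH_{-1}$.

\begin{lemma}\label{lem:range}
For $\alpha>0$, the set $(\alpha-\mathcal L)\mathcal P$ is dense in $\cH_{-1}$. The inverse of $\alpha-\mathcal L$ extends to a bounded operator $\mathcal R_\alpha:\cH_{-1}\to\cH_1$.
\end{lemma}

\begin{proof}
Suppose that $f'\in\cH_1$ annihilates the range, and let $f'_n$ be its chaos components. Then $\langle f,(\alpha+\cS)f'\rangle=\mathfrak b(f,f')$ for all $f\in\mathcal P$. By \eqref{eq:sector}, this extends to $f=\sum_{m\le n}f'_m$. Antisymmetry leaves only one term on the right, so that
\[
\min(\alpha,1)\sum_{m\le n}|f'_m|_1^2\le\mathfrak b(f'_n,f'_{n+1})\le C\sqrt{n+1}\,|f'_n|_1|f'_{n+1}|_1 .
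\]
Divide by $\sqrt{n+1}$ and sum over $n$. The right side has a finite sum, and the left side has an infinite sum unless $f'=0$. This proves the density. The second claim follows from $\langle(\alpha-\mathcal L)f,f\rangle=\langle f,(\alpha+\cS)f\rangle$.
\end{proof}

\subsection{It\^o's formula}
Let $u$ be an energy solution, and fix $\varphi\in\cT$. By \eqref{eq:energy}, the processes $\mathcal B^\delta_t=g\int_0^tB^\delta(u_r,\varphi')\,dr$ converge in $L^2$ to
\[
\mathcal B_t=u_t(\varphi)-u_0(\varphi)-\int_0^tu_r(\cD^*\varphi)\,dr-M_t(\varphi).
\]
In particular, $M(\varphi)$ is linear in $\varphi$. Write $\mathcal B_{s,t}$ for an increment over a time $h=t-s\le1$. We have
\[
\|\mathcal B^\delta_{s,t}\|\le Ch\delta^{-1/2},\qquad\|\mathcal B_{s,t}-\mathcal B^\delta_{s,t}\|\le C\delta^{1/4}h^{1/2}.
\]
The choice $\delta=h^{2/3}$ gives $\|\mathcal B_{s,t}\|\le Ch^{2/3}$. Using the first bound for $\delta\ge h^{2/3}$ and the second otherwise, we also get $\|\mathcal B^\delta_{s,t}\|\le Ch^{2/3}$ for all $\delta$. By interpolation,
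\begin{equation}\label{eq:holder}
\|\mathcal B_{s,t}-\mathcal B^\delta_{s,t}\|\le C\delta^{1/40}h^{0.65}.
\end{equation}
It follows that $\mathcal B$ has a continuous version with zero quadratic variation, and that $\|u_t(\varphi)-u_s(\varphi)\|\le Ch^{1/2}$. Since all moments of $u_t(\varphi)$ are bounded, H\"older's inequality gives $\|f(u_t)-f(u_s)\|\le Ch^{0.45}$ for every $f\in\mathcal P$.

We use the sewing lemma \cite[Lemma 4.2]{FH} in the space $L^1$, in the following form. Let $Y$ and $Z$ be H\"older continuous in $L^2$, with constants $K_1,K_2$ and exponents $a,b$ such that $a+b>1$. Then the left Riemann sums of $\int Y\,dZ$ converge in $L^1$, and
\[
\Big\|\int_s^tY\,dZ-Y_s(Z_t-Z_s)\Big\|_{L^1}\le CK_1K_2h^{a+b}.
\]
Applying this to $Z=\mathcal B$, and to $Z=\mathcal B-\mathcal B^\delta$ with \eqref{eq:holder}, we obtain
\begin{equation}\label{eq:young}
\begin{gathered}
\int_0^tf(u_r)\,d\mathcal B_r=\lim_{\delta\to0}g\int_0^tf(u_r)B^\delta(u_r,\varphi')\,dr\quad\text{in }L^1,\\
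\Big\|\int_0^tf(u_r)\,d\mathcal B_r-f(u_0)\mathcal B_t\Big\|_{L^1}\le Ct^{1.1}\quad(t\le1).
\end{gathered}
\end{equation}

It\^o's formula holds for a continuous semimartingale plus a continuous process of zero quadratic variation, with the integrals defined by left Riemann sums \cite{Fol}. Together with \eqref{eq:young}, it shows that for $f\in\mathcal P$,
\begin{equation}\label{eq:ito}
M^f_t=f(u_t)-f(u_0)-\int_0^t\mathcal L_0f(u_r)\,dr-\lim_{\delta\to0}\int_0^t\mathcal G^\delta f(u_r)\,dr
\end{equation}
is a martingale with variance $2t\langle f,\cS f\rangle$.

\begin{proposition}\label{prop:uniq}
All energy solutions of \eqref{eq:SBE} have the same finite-dimensional distributions. They are Markov processes with resolvent $\mathcal R_\alpha$.
\end{proposition}

\begin{proof}
Add \eqref{eq:ito} to the same formula for the reversed process. The terms with $\mathcal A_0$ and $\mathcal G^\delta$ cancel. So $2\int_s^t\cS f(u_r)\,dr$ is a sum of two martingale increments, each of variance $2(t-s)\langle f,\cS f\rangle$. For $F=(1+\cS)f$, this gives
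\[
\Big\|\int_s^tF(u_r)\,dr\Big\|\le C(1+t-s)\,|F|_{-1}.
\]
Since $\mathcal P$ is a core for $\cS$, the bound holds for all $F\in L^2$. The time integral therefore extends continuously to $F\in\cH_{-1}$. By Lemma~\ref{lem:gen}, formula \eqref{eq:ito} now says that $f(u_t)-\int_0^t\mathcal Lf(u_r)\,dr$ is a martingale.

Let $(\mathcal F_s)$ be the filtration of $u$. Integrating the martingale identity against $\alpha e^{-\alpha t}dt$ gives
\[
f(u_s)=\E\Big[\int_0^\infty e^{-\alpha t}(\alpha-\mathcal L)f(u_{s+t})\,dt\;\Big|\;\mathcal F_s\Big],
\]
where the integral is defined by integration by parts and is continuous for the norm of $\cH_{-1}$. By Lemma~\ref{lem:range}, for every $F\in L^2$,
\[
\E\Big[\int_0^\infty e^{-\alpha t}F(u_{s+t})\,dt\;\Big|\;\mathcal F_s\Big]=\mathcal R_\alpha F(u_s).
\]
The map $t\mapsto F(u_{s+t})$ is continuous in $L^2$. By uniqueness of Laplace transforms, $\E[F(u_{s+t})\,|\,\mathcal F_s]=P_tF(u_s)$ for operators $P_t$ determined by $(\mathcal R_\alpha)_{\alpha>0}$. These operators and the white noise law of $u_0$ determine all finite-dimensional distributions.
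\end{proof}

\section{Identification of limit points}\label{sec:ident}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At each time, $u^N_t(\varphi)$ is a normalized sum of independent variables. Its moments are bounded, and $u^N_t$ converges in law to a standard white noise. Corollary~\ref{cor:dec} with $\delta=1$ gives, for $\varphi\in\cT$ and uniformly in $|t-s|\le1$,
\begin{equation}\label{eq:equi}
\|u^N_t(\varphi)-u^N_s(\varphi)\|\le C|t-s|^{1/2}+o(1).
\end{equation}
Given any sequence $N\to\infty$, extract a subsequence along which the finite-dimensional distributions of $u^N$ converge at rational times, for a countable dense set of test functions. By \eqref{eq:equi} and $\|u^N_t(\varphi)\|\to\|\varphi\|_{L^2}$, they then converge at all times and for all Schwartz test functions. The limit $u$ satisfies condition (i) of Definition~\ref{def:es}.

Fix $\varphi\in\cT$. Along a further subsequence, $M^N(\varphi)$ converges jointly with $u^N$ to a process $M(\varphi)$. By Proposition~\ref{prop:QV}, this is a Brownian motion with variance $q(\varphi)t$. The uniform $L^2$ bound shows that it is a martingale in the joint filtration of $u$ and $M(\varphi)$.

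We next pass to the limit in the quadratic term. For a Schwartz kernel $K$ on $\R^2$, consider the centred quadratic form in the variables $\bar e_x/\sqrt{\chi N}$ whose coefficients are $K$, rescaled and periodized like the test functions. By independence, its variance is at most $C\|K\|^2_{L^2}+o(1)$. Approximate the kernel $\varphi'(x)\rho_\delta(y-x)$ in $L^2(\R^2)$ by finite sums of tensor products from $\cT$. Then $B^{N,\delta}_r(\varphi')$ is approximated in $L^2$, uniformly in $r$ and in large $N$, by a quadratic polynomial in finitely many fields $u^N_r(\varphi_i)$. The same polynomial approximates $B^\delta(u_r,\varphi')$. By \eqref{eq:equi} and the moment bounds, time integrals of such polynomials are uniformly approximated by Riemann sums.

All the terms in Corollary~\ref{cor:dec} therefore converge jointly in law, and Fatou's lemma gives \eqref{eq:energy}. Letting $\delta\to0$ shows that $M(\varphi)$ is adapted to $u$. This proves (ii).

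The reversed chain has parameters $(-c,-J)$, hence $(-v,-w,-g)$. None of our estimates changes when the test function is translated by an arbitrary amount. The same argument thus proves (iii).

Every subsequential limit is an energy solution, and Proposition~\ref{prop:uniq} gives convergence of the whole family. Moments converge by uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
(a) On the same ring, $u^{aN}_t(\varphi)=a^{-1/2}u^N_{a^{3/2}t}(\varphi(\cdot/a))$. Apply Theorem~\ref{thm:main} to both sides.

(b) Let $f\in\mathcal P$. The martingale property and \eqref{eq:young} give
\begin{align*}
\E\big[(u_t(\varphi)-u_0(\varphi))f(u_0)\big]&=\int_0^t\E[u_r(\cD^*\varphi)f(u_0)]\,dr+\E[f(u_0)\mathcal B_t]\\
&=t\,\E[u(\cD^*\varphi)f]+tg\int\varphi'(x)\,\E[D_x^2f]\,dx+o(t).
\end{align*}
The choices $f=u(\psi)$ and $f=u(\psi)^2$ yield \eqref{eq:two} and \eqref{eq:three}.

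(c) By \eqref{eq:two}, $\|u_t(\varphi)-u_0(\varphi)\|^2=q(\varphi)t+o(t)$, and $q(\varphi)>0$ for $\varphi\neq0$. With a scaling function $f$ of finite variance, this quantity would be
\[
2\int|\hat\varphi(\xi)|^2\big(1-\operatorname{Re}\hat f(\xi t^{2/3})\big)\frac{d\xi}{2\pi}=O(t^{4/3}).
\]

(d) Third moments of a centred Gaussian process vanish, so \eqref{eq:three} excludes Gaussianity. Suppose that the two-point function is the kernel of a L\'evy process. By \eqref{eq:two}, we must have $\E[u_t(\varphi)u_0(\psi)]=\langle e^{t\cD^*}\varphi,\psi\rangle$. Take $\varphi\in\cT\setminus\{0\}$ and let $f=\mathcal R_1[u(\varphi)]$. Its first chaos component is then $f_1=u(\varphi_1)$, where $\varphi_1=(1-\cD^*)^{-1}\varphi$. The identity $\langle(1-\mathcal L)f,f\rangle=|f|_1^2$ passes to the limit defining $\mathcal R_1$, and gives
\[
|f|_1^2=\langle u(\varphi),f\rangle=\langle u(\varphi),f_1\rangle=|f_1|_1^2 .
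\]
Hence $f=f_1$. Testing $(1-\mathcal L)f=u(\varphi)$ against $u(\psi)^2-\|\psi\|_{L^2}^2$ and using \eqref{eq:form}, we get $g\int\varphi_1'\psi^2=0$ for all $\psi\in\cT$. This is impossible when $g\ne0$.
\end{proof}

\appendix
\section{Coupling matrices}

Under $\mu_{m,T}$, the mean energy is $\mathsf e=\frac12m^2+\frac32T$. The macroscopic currents of energy and volume are
\[
\mathsf j_1=\tfrac c2m^2+\Phi\big(\tfrac23(\mathsf e-\tfrac12m^2)\big),\qquad\mathsf j_2=cm .
\]
At $(m,T)=(0,1)$, their Jacobian matrix in the variables $(\mathsf e,m)$ is $\operatorname{diag}(v,c)$. The normalized modes are $\bar e/\sqrt\chi$ and $\eta$. Expanding the currents to second order in these modes gives
\[
\mathbf G^1=\begin{pmatrix}g&0\\0&w/\sqrt6\end{pmatrix},\qquad\mathbf G^2=0 .
\]
For $w\neq0$ and $g\ne0$, this is the situation \eqref{eq:cell}, labelled (mod-KPZ, diff) in \cite[Table 1]{DS}. The second mode is indeed diffusive. By \eqref{eq:cons}, the Fourier transform of its two-point function is exactly $\exp(-\tau(1-\cos k+ic\sin k))$.

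\end{document}
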